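# The quasi-isometry classification of nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quasi-isometric simply connected nilpotent Lie groups are isomorphic. Consequently, two finitely generated torsion free nilpotent groups are quasi-isometric exactly when their real Mal'tsev completions are isomorphic.

## 1 Introduction

### 1.1 Quasi-isometries.

**Definition 1.1.** A map $f$ of metric spaces is a *quasi-isometry* if, for some $C$, its image is $C$-dense and $C^{-1}d(p,q)-C\le d(f(p),f(q))\le Cd(p,q)+C$ for all $p,q$.

A finitely generated torsion free nilpotent group $\Gamma$ is a cocompact lattice in its real Mal'tsev completion $\widehat\Gamma$, so the two are quasi-isometric. A long-standing conjecture says that the large scale geometry of $\Gamma$ determines $\widehat\Gamma$ (see [Co]). The obstruction to translation-like actions found by Cohen and Pengitore [CP] detects only the asymptotic cone, which is the graded group associated to $\widehat\Gamma$.

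**Examples of quasi-isometries.** A quasi-isometry can be far from every homomorphism.

- Every bilipschitz contactomorphism of a Heisenberg group is a quasi-isometry.
- Xie [Xi] constructed shear maps of nilpotent groups which are not at bounded distance from any affine map.

**Known obstructions to quasi-isometries.**

- Pansu [Pa] proved that quasi-isometric nilpotent groups have isomorphic asymptotic cones.
- Shalom [Sh] proved that they have the same Betti numbers, and Sauer [Sa] that they have the same real cohomology ring. Gotfredsen and Kyed [GK] extended this to Lie groups without lattices. Antonelli and Young [AY] reproved it by averaging over limits of translates of the map.
- Llosa Isenrich, Pallier and Tessera [LPT] separated further groups from their cones using Dehn functions.
- Mukherjee, Samanta and Thandar [MST] showed that the extreme mean slopes of a quasi-isometry extend to isomorphisms of cones and of cohomology rings.

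A recent preprint of Das [Da] announces the conjecture, as a consequence of the assertion that integrable measure equivalence determines $\widehat\Gamma$. That assertion conflicts with the theorem of Delabie, Llosa Isenrich and Tessera [DLT] that nilpotent groups with isomorphic cones are integrably measure equivalent. We make no use of [Da].

### 1.2 Nilpotent groups.

Our main theorem confirms the conjecture.

**Theorem 1.2.** *Quasi-isometric simply connected nilpotent Lie groups are isomorphic. In particular, finitely generated torsion free nilpotent groups $\Gamma$ and $\Delta$ are quasi-isometric if and only if $\widehat\Gamma\cong\widehat\Delta$.*

Theorem 1.2 is proved in §6.3 as Theorem 6.3. It sharpens the conclusion of [CP] when the Lipschitz injection considered there is uniformly proper. The two groups have the same dimension by [CP], so the injection is a quasi-isometry [FS], and $\widehat\Gamma\cong\widehat\Delta$.

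**Straightening.** Given a quasi-isometry $G\to H$, we take a smallest ideal $\mathfrak b\subset\mathfrak h$ modulo which it is subpolynomially close to a homomorphism. The main work is to show that $\mathfrak b$ has step at most two, and that the subpolynomial error acts almost trivially on it. An averaging argument then produces the isomorphism.

**Weights.** The usual asymptotic cone forgets the brackets that we need. We rescale instead by a filtration of $\mathfrak b$ which records how fast the map deviates from a homomorphism along a few chosen lines. This filtration is minimal, so any polynomial improvement in the deviation is a contradiction.

**Blocks.** Most such improvements come from linear arguments. What remains are certain Carnot subquotients, called blocks, on which the rescaled maps may be far from affine. An extremal argument shows that irreducible blocks have step at most two. A conservation law for horizontal cycles deals with step two.

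## 2 Background

All nilpotent Lie groups are connected and simply connected. We write $\mathfrak g_j$ for the lower central series, $\langle S\rangle$ for the subgroup generated by a subspace $S$, and $L_q$ for left translation. The *increment* of a map $\phi$ along $q$ at $p$ is $\phi(p)^{-1}\phi(pq)$. An *$a$-line* is a curve $t\mapsto pe^{ta}$, and $D_a$ is the derivative along it. For a linear functional $\xi$ we put $a\xi=-\xi\circ\operatorname{ad}a$. The letters $c,C$ denote small and large positive constants, which may change from line to line.

### 2.1 Homogeneous groups.

A *homogeneous group* is one whose Lie algebra is graded by positive real weights. It has dilations and a homogeneous left-invariant quasi-distance $d$, with balls $B(\rho)$ and $|p|=d(1,p)$. It is *Carnot* if it is generated by its lowest layer. By Pansu's theorem [Pa], a bilipschitz map of Carnot groups is differentiable almost everywhere, and its differentials are graded isomorphisms.

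We use three elementary facts repeatedly.

- **(W) Words.** If $Y$ is a bounded combination of Lie monomials in $X_1,\dots,X_k$, then $e^Y$ is a word of bounded length in elements $e^{tX_i}$ with $t$ bounded.
- **(M) Mautner's argument.** A uniformly continuous map which is constant on $b$-lines is constant on the cosets of the ideal generated by $b$. To see this, apply (W) to $[a,b]=[\epsilon a,b/\epsilon]$ and let $\epsilon\to0$.
- **(S) Subdivision.** On a curve which is $1/\alpha$-Hölder for $d$, the coordinates of weight greater than $\alpha$ are determined by the others, since their increments over a time $t$ are $o(t)$. In particular, if the increments lie in a graded subalgebra in weights at most $\alpha$, then they lie in it entirely.

For objects depending on a large parameter $r$, *negligible* means $O(r^{-c})$. A statement holds *nearly* if it holds up to negligible errors on $B(r^c)$. Facts (M) and (S) hold nearly for maps satisfying
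$$d(\phi(p),\phi(q))\le r^{o(1)}d(p,q)+Cr^{-c}.\tag{2.1}$$
One takes $\epsilon$, or the mesh of the subdivision, to be a small negative power of $r$.

### 2.2 Systems whose solutions are polynomials.

Part (a) below is a version of the usual criterion for finite type (compare [DR]).

**Lemma 2.1.** *Let $\Phi$ be a free nilpotent group.*

*(a) Let $L$ be a homogeneous left-invariant linear system. Suppose it has no nonzero solution $e^\zeta\hat u$ with $\hat u$ constant and $\zeta:\Phi\to\mathbb C$ a nonzero homomorphism. Then every derivative of $u$ of sufficiently high order is a combination of derivatives of $Lu$.*

*(b) Call the generators $x,n,y_1,y_2,\dots$. Let $h$ be nearly Hölder and of polynomial growth, with constants $r^{o(1)}$. If $(D_x^2-D_n)h$ and a power of each $D_{y_i}$ applied to $h$ are negligible as distributions, then $h$ is nearly a polynomial of bounded degree.*

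*Proof.* (a) Let $\mathcal M$ be the graded module over the enveloping algebra presented by $L$. We must show that $\dim\mathcal M<\infty$. By the Nullstellensatz this holds after dividing by the derived algebra. By induction we may assume $\dim\mathcal M/z\mathcal M<\infty$ for a homogeneous central element $z$ of the derived algebra. Then $\mathcal M$ is finitely generated over $\mathbb R[z]$. As a sum of commutators, $z$ has trace zero on $\mathcal M\otimes\mathbb R(z)$. So $\mathcal M$ is a torsion module, and is finite dimensional.

(b) Give $n$ weight 2 and the other generators weight 1. Let $P_i$ be the given operators, and choose $m_i$ so that $\mathcal R=\sum(P_i^*P_i)^{m_i}$ is homogeneous. In a unitary representation, a smooth vector killed by $\mathcal R$ is killed by every generator, by skew-adjointness. Helffer and Nourrigat [HN] proved that a homogeneous left-invariant operator is hypoelliptic if it is injective on the smooth vectors of each nontrivial irreducible unitary representation. The closed graph theorem and scaling then give, for a derivative $D$ of degree $j$,
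$$\sup_{B(1)}|Dh|\le C\rho^{-j}\sup_{B(\rho)}|h|+C\rho^C\|\mathcal Rh\|_{C^m(B(\rho))}.$$
Apply this to a left mollification of $h$, with $j$ large and $\rho$ a small power of $r$. ∎

### 2.3 Choosing scales.

**Lemma 2.2.** *Suppose $\Lambda\ge1$, $\Lambda(r)\to\infty$ and $\liminf\log\Lambda(r)/\log r=0$. For each $\eta>0$ there are arbitrarily large $r$ with $\Lambda(r)\le r^\eta$ and $\Lambda(tr)\ge\frac12\min(1,t)^\eta\Lambda(r)$ for all $t$.*

*Proof.* Take $r_1$ large with $\Lambda(r_1)\le r_1^{\eta/4}$. Choose $r$ to minimize $\Lambda(r)\max(1,r_1/r)^\eta$ to within a factor of 2. ∎

## 3 Bilipschitz maps of homogeneous groups.

### 3.1 Parallel cosets.

We call a map $\chi$ *almost Lipschitz with small displacement* if, on $B(\Lambda)$,
$$d(\chi p,\chi q)\le\Lambda^\eta(d(p,q)+\Lambda^{-1}),\qquad d(\chi p,p)\le\Lambda^\eta(1+|p|)^{1-c}.$$
Here $\Lambda$ is large and $\eta$ is sufficiently small in terms of $c$ and the group. For a globally defined map we require this for all large $\Lambda$. If $\phi$ and $\phi^{-1}$ satisfy the first bound, then $\phi L_q\phi^{-1}$ satisfies both, because $|p^{-1}qp|\le C(1+|p|)^{1-c}$.

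The next lemma adapts an idea of Le Donne and Xie [LX].

**Lemma 3.1.** *Suppose such a map $\chi$ permutes the cosets of a graded ideal $I$, up to errors $\Lambda^{-1}$. For $p,q\in B(\Lambda^\eta)$, the elements $k=\chi(p)^{-1}\chi(pq)$ and $q$ act in the same way on $I/[I,I]$, up to a negative power of $\Lambda$.*

*Proof.* We ignore errors of that size. Let $T$ be a small power of $\Lambda$, much larger than $\Lambda^\eta$. For $b\in I$, let $A_p(b)\in I/[I,I]$ be the mean increment of $\chi$ along $e^b$ at the points $py$, where $y\in\exp I\cap B(T)$. This ball is almost invariant under translation and conjugation by much smaller elements. Hence $A_p$ is a linear endomorphism of $I/[I,I]$, and
$$A_{pq}=\operatorname{Ad}(k)^{-1}A_p\operatorname{Ad}(q).$$
In the last formula we used that the increments along $q$ at the points $py$ differ from $k$ by a bounded $I$-valued function, whose contribution telescopes.

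It remains to see that $A_p=1$. Let $b$ have weight $\beta$. The component of $A_p(tb)$ of weight $\beta'$ is at most $\Lambda^{C\eta}t^{\beta'/\beta}$. Taking $t$ large or small, linearity shows that it vanishes unless $\beta'=\beta$. Taking $t^{1/\beta}=T^{1-c/2}$, the displacement bound shows that the component of $A_p(b)$ of weight $\beta$ is $b$. ∎

### 3.2 Horizontal cycles.

The complex used here goes back to Rumin [Ru]. Its behavior under bilipschitz maps of Heisenberg groups is studied in [KMX].

**Lemma 3.2.** *Each non-abelian Carnot group $N$ has a nonzero homomorphism $\xi:N\to\mathbb R$ with the following property. Let $\phi_t$, $0\le t\le1$, be uniformly Lipschitz maps of $N$ with $\phi_0=\mathrm{id}$. If $t\mapsto\phi_t(p)$ is locally uniformly Hölder with exponent $\rho>1/2$, then $\xi\circ\phi_1=\xi$.*

*Proof.* Let $W$ be the first layer and $U$ the enveloping algebra. Let $I_k\subset\Lambda^kW$ be the kernel of the Chevalley–Eilenberg boundary. Then $U\otimes I_*$ is the complex of currents supported at $1$ which are horizontal and have horizontal boundary.

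Suppose $\mathfrak n$ acted trivially on its top nonzero homology group $H_j$. Then $H_{\dim N}(\mathfrak n,H_j)\ne0$ would survive in the hyperhomology spectral sequence. That sequence converges to $I_*$, which vanishes above degree $\dim W<\dim N$. So there are a homogeneous $k$-cycle $\Sigma$ and an $a\in W$ such that $a\Sigma$ is not a boundary.

Choose a homogeneous polynomial $k$-form $\vartheta$ which vanishes on boundaries but not on $a\Sigma$. After adding a form of weight $k+1$, we may assume that $d\vartheta$ involves only left-invariant forms of weight at least $k+2$. By homogeneity, $\xi(g)=\langle g\Sigma,\vartheta\rangle$ is a nonzero homomorphism. Convolving with a symmetric bump function makes $\Sigma$ smooth and compactly supported without changing $\xi$.

Consider the Riemannian metric in which the $j$th layer is stretched by $\epsilon^{-j}$. Smooth each $\phi_t$ so that it moves a bounded amount and is uniformly Lipschitz in this metric. Here $\Sigma$ has mass $O(\epsilon^{-k})$ and $d\vartheta$ has norm $O(\epsilon^{k+2})$. By Stokes' theorem, $\langle\phi_{t*}\Sigma,\vartheta\rangle$ changes by $O(\epsilon^2)$ over a time $\epsilon^{1/\rho}$. Its total change is $O(\epsilon^{2-1/\rho})$, which tends to $0$.

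Now shrink $\Sigma$ by a factor $\lambda$ and move it to $p$, and move $\vartheta$ to $\phi_1(p)$. If $m$ is the homogeneous degree of the original cycle, the pairing is $\lambda^m\xi(\phi_1(p)^{-1}p)$ at time $0$ and $O(\lambda^{m+1})$ at time $1$. Let $\lambda\to0$. ∎

### 3.3 Two-step groups.

**Lemma 3.3.** *Let $N_0$ be a two-step group with Lie algebra $S\oplus A\oplus[S,S]\oplus[S,A]\oplus[A,A]$, in which no nonzero element of $S$ commutes with $S$. Give $S$ weight $1$ and $A$ a weight in $[1,2)$. Let $\chi:N_0\to N_0$ be almost Lipschitz with small displacement. Suppose $\chi$ maps the cosets of $\langle S\rangle$ onto such cosets by uniformly bilipschitz maps, whose differentials $T$ satisfy $[(T-1)S,A]=0$. Then the $S$-coordinate $v$ of $\chi$ is constant on $A$-lines.*

*Proof.* Let $K$ be the group generated by the differentials $T$. If $L\subset S$ is $K$-invariant, then $\chi$ permutes the cosets of $\langle L\rangle$ and, by (M), those of the ideal generated by $L$. Let $F$ be the projection of $\chi$ to $\langle S\rangle$. It is Hölder of exponent greater than $1/2$ on $A$-lines. Let $M$ be the smallest invariant subspace containing the increments of $v$ on $A$-lines. We must show that $M=0$.

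**The case $[M,M]=0$.** For $a\in A$ and $x\in S$, write $m=e^{[a,x]}$ as the commutator of $e^{ta}$ and $e^{x/t}$. The increments of $F$ along the long sides lie in $\exp M$ and have size $o(t)$. Those along the short sides have size $O(1/t)$. Letting $t\to\infty$ gives $F(pm)=F(p)e^{\mu(p)}$ with $\mu(p)\in M$.

Both $F(p)$ and $F(pm)$ are horizontal along $S$-lines, so $[\mu,D_xv]=0$ for all $x\in S$. Thus $\mu=0$, and $F$ is invariant under $[A,S]$. The same horizontality argument now applies with $e^a$ in place of $m$, and gives $M=0$.

**The case $[M,M]\ne0$.** Let $M_0=\{\mu\in M:[\mu,M]=0\}$, and let $L/M_0$ be an irreducible submodule of $M/M_0$. Lemma 3.1, applied to the ideal generated by $L$, gives $[M,L]\subset[L,L]$. From now on we work modulo $M_0$. The bracket on $L$ is then nondegenerate.

The unipotent radical of the Zariski closure of $K$ fixes $L$ and $[L,L]$. So it moves vectors of $M$ only by elements commuting with $L$. It follows that $L$ has an invariant complement $L'$ in $M$.

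We claim that $[L,L']=0$. On a coset of $\langle M\rangle$, the $L$-coordinate of $F$ is constant along the ideal generated by $L'$, and vice versa. Apply $F$ to the closed loop $[e^P,[e^P,q]]$, where $P\in L$ and $q\in\langle L'\rangle$. We get $[k_1^{-1}k_2,k]=1$, where $k_1,k_2$ are consecutive increments along $e^P$ and $k\in\langle L'\rangle$ is arbitrary. So the brackets of the $L$-coordinate with $L'$ are affine on $P$-lines. Small displacement gives $[(T-1)P,L']=0$. The vectors $(T-1)P$ span $L$, which proves the claim.

These vectors also commute with $A$. So sliding a coset of $\langle L\rangle$ along an $A$-line, and discarding the $L'$-coordinate of $F$, gives a path of bilipschitz maps of $\langle L\rangle$ which is Hölder of exponent greater than $1/2$. By Lemma 3.2, a nonzero character is constant along this path. So are its images under $K$, which span $L^*$. Hence $M\subset L'$, a contradiction. ∎

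## 4 The weight filtration.

Fix quasi-isometric nilpotent Lie groups $G$ and $H$ of step at most $s$, with left-invariant Riemannian metrics.

### 4.1 Straightening.

After smoothing, there is a quasi-isometry $f:G\to H$ with $f(1)=1$ for which $\omega=f^{-1}df$ and all its derivatives are bounded. The translates $f_y(q)=f(y)^{-1}f(yq)$ have compact closure $X$.

**Definition 4.1.** Such a map is *straight* modulo an ideal $\mathfrak b\subset\mathfrak h$, with group $B$, if
$$f(y)B=\pi(y)e^{w(y)}.$$
Here $\pi:G\to H/B$ is a homomorphism, $w$ takes values in the center of $\mathfrak h/\mathfrak b$, and $|w(yq)-w(y)|\le C_\epsilon(1+|q|)^\epsilon$ for every $\epsilon>0$.

Every $f$ is straight modulo $\mathfrak h$. Choose $f$ and $\mathfrak b$ so that $\dim\mathfrak b$ is least, and then so that the span $\mathfrak w$ of the values of $w$ has least dimension. Straightness passes to limits of translates, so we may assume that $X$ is a minimal $G$-space. Lift $\mathfrak w$ to a subspace of $\mathfrak h$. No nonzero functional on $\mathfrak w$ is bounded on $w$, since a bounded component could be absorbed into $f$.

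Put $\tilde f=fe^{-w}$, and define $\tilde f_y$ from $f_y$ in the same way. With $\Delta=w(yg)-w(y)$ we have
$$\tilde f_y(g)^{-1}\tilde f_y(gq)=e^{\Delta}\tilde f_{yg}(q)e^{-\Delta}b,\tag{4.1}$$
where $b\in B$ is bounded by a power of $|\Delta|+|w(ygq)-w(yg)|+1$.

We study the self-maps of $H$ given by
$$\psi_g=\tilde f_y\circ L_g\circ\tilde f_z^{-1}\qquad(y,z,g\in G).$$
We choose the coarse inverse so that $\psi_g$ induces a left translation of $H/B$.

The symbol $\lesssim$ hides a factor $C_\epsilon R^\epsilon$, for every $\epsilon>0$ and uniformly in $y$ and $z$. Here $R$ bounds the sizes of $g$ and of the points involved. When we improve such an estimate by a power of a scale $r$, we may assume that $R$ is a power of $r$, so that the hidden factor is $r^{o(1)}$.

### 4.2 Exponents and weights.

For $a\in\mathfrak h$, consider two increments $k,k'$ along $e^{ta}$, with the same $y,z$ but any values of $g$ and any base points. For $\xi\in\mathfrak b^*$, let $\nu_a(\xi)$ be the least $\rho\ge0$ such that $|\xi(\log k^{-1}k')|\lesssim(1+|t|)^\rho$. For $0<\rho\le1$, let $D_a^\rho\subset\mathfrak b$ be the common kernel of the $\xi$ with $\nu_a(\xi)<\rho$.

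Fix $x\in\mathfrak h$ and $n\in\mathfrak b$. The *seeds* are:

- the vectors of a basis of $\mathfrak h$, with weight $\sigma=1/2s$;
- the vector $x$, with weight $1$;
- the vector $n$, with weight $2$.

Consider decreasing, left-continuous filtrations $(E^\beta)_{\beta\ge0}$ of $\mathfrak b=E^0$. Say that $a$ has *speed* $\alpha$ if $[a,E^\beta]\subset E^{\beta+\alpha}$ and $D_a^\rho\subset E^{\rho\alpha}$ for all $\beta,\rho$. Call $E$ *admissible* if each seed has speed equal to its weight and each $a\in E^\alpha$ has speed $\alpha$.

The filtration $\mathfrak b\cap\mathfrak h_{\lceil\beta/2\rceil}$ is admissible, and so is any intersection of admissible filtrations. **Let $E$ be the smallest one.** The *weight* of $\xi\in\mathfrak b^*$ is the least $\beta$ with $\xi(E^{>\beta})=0$.

**Lemma 4.2.** *Every nonzero functional has positive weight.*

*Proof.* Let $\xi$ have weight $0$. Then $\mathfrak b'=\ker\xi$ is an ideal containing $[\mathfrak h,\mathfrak b]$. Modulo $B'$, the increments of $\tilde f$ along a given $q$ differ from one another by central elements of size $\lesssim1$.

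Average these increments over the $R$-ball to get $\pi_R(q)$. On the $\sqrt R$-ball, $\pi_R$ is multiplicative up to an error $\lesssim R^{-1/2}$. So $\pi_R^{-1}\pi_{2R}$ is almost additive and $\lesssim1$ there, and is therefore $\lesssim R^{-1/4}$ on the $R^{1/4}$-ball. Thus $\pi_R$ converges to a homomorphism $\pi':G\to H/B'$ at subpolynomial distance from $\tilde f$.

This construction is uniform over the translates $f_y$, and by (4.1) it assigns $\operatorname{Ad}(e^{-w(y)})\pi'$ to $f_y$. Hence $w$ is bounded modulo the center of $\mathfrak h/\mathfrak b'$. After absorbing the bounded part, $f$ is straight modulo $\mathfrak b'$. This contradicts the choice of $\mathfrak b$. ∎

Write $E(r)$ for the elements $e^b\in B$ with $|\xi(b)|\lesssim r^\beta$ whenever $\xi$ has weight $\beta$. Let $\mathfrak l_a$ be the intersection of $\mathfrak b$ with the ideal generated by $[\mathfrak h,a]$.

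**Lemma 4.3.** *Let $a$ have speed $\alpha$. For each $y,z$ there is a uniformly bounded $a'\in a+\mathfrak l_a$ with*
$$a'\equiv\operatorname{Ad}(e^{w(z)-w(y)})a\pmod{E^\alpha}$$
*such that all increments along $e^{ta}$, $t\ge1$, lie in $e^{ta'}E(t^{1/\alpha})$.*

*Proof.* First work modulo $E^\alpha$, where $a$ and $\mathfrak l_a$ commute with $\mathfrak b$. Write an increment as $e^{ta}e^{d(t)}$, and put $\delta=\operatorname{Ad}(e^{w(z)-w(y)})a-a$. We show that $|\xi(d(t)-t\delta)|\lesssim t^{\beta/\alpha}$ by induction on the weight $\beta<\alpha$ of $\xi$.

By the inductive hypothesis, the Campbell–Hausdorff corrections to $\xi$ have this size. So, up to this error, $\xi(d(t))$ is additive under concatenation and independent of $g$ and the base point. Doubling $t$ repeatedly, we see that $\xi(d(t))/t$ converges at the rate $t^{\beta/\alpha-1}$ to a limit independent of those choices. Formula (4.1) with $g=y^{-1}z$ identifies the limit as $\xi(\delta)$.

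Taking $t=1$ shows that $\delta$ is bounded modulo $E^\alpha$, which lets us choose $a'$. Now write the increment as $e^{ta'}e^{d(t)}$. For $\beta\ge\alpha$, induction on $\beta$ shows that $\sup|\xi(d(2t))|-2\sup|\xi(d(t))|\lesssim t^{\beta/\alpha}$, which gives the bound. ∎

By (W), the same kind of estimate holds along words. In particular, elements of $\mathfrak l_a$ have speed $\alpha+\sigma$. For the same reason, admissibility of a filtration with positive weights need only be checked on the seeds and an adapted basis.

### 4.3 Rescaled maps.

Let $\mathfrak e=\bigoplus E^\beta/E^{>\beta}$. Let $\mathfrak f$ be the semidirect product of $\mathfrak e$ with the free nilpotent algebra on the seeds. If $\varsigma$ is a word in the seeds and $\varsigma'$ is the same word in the vectors $a'$, write
$$\psi_g(p\varsigma b)=\psi_g(p)\varsigma'b'\qquad(b,b'\in B).$$
Conjugate the map $(\varsigma,b)\mapsto(\varsigma,b')$ by the dilation of ratio $r$. This gives a *rescaled map* $\phi$ of the homogeneous group $\exp\mathfrak f$, of *scale* $r$.

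The rescaled group laws nearly agree with that of $\exp\mathfrak f$. By Lemma 4.3, both $\phi$ and its coarse inverse satisfy (2.1). We put
$$u(q)=\log(q^{-1}\phi(q))\in\mathfrak e.$$

**Lemma 4.4.** *Changing $g$ and $p$ within a bounded set changes $\phi$ negligibly, uniformly in $y,z$. For fixed $y,z$, the maps $\phi$ tend to the identity on $\exp\mathfrak e$ as $r\to\infty$, and to a homomorphism on $\exp\mathfrak f$.*

*Proof.* A change of $p$ is a negligible translation. To treat $g$, take $p=1$ and let $q\in H$ come from a point of the rescaled unit ball. Let $j$ be a very small power of $r$, and put $q_i=\tilde f_z(g^i\tilde f_z^{-1}q)$ for $0\le i\le j$. We first show that $q_i$ is negligibly close to $q$.

Join $1$ to $q$ by $m\le r^{Cc}$ steps of rescaled size $r^{-c}$. This writes $\tilde f_z^{-1}q$ as a product $\zeta=\zeta_1\cdots\zeta_m$. By Lemma 4.3, right multiplication by any $\zeta_l^{\pm1}$, at any point, moves $\tilde f_z$ negligibly. The vector $\operatorname{Ad}(\zeta^{-1})\log g^i$ is a signed sum of $O(m^s)$ conjugates of $\log g^i$, each by at most $s$ of the $\zeta_l$. Express this sum using a basis of maximal volume chosen among the conjugates. By (W), $\zeta^{-1}g^i\zeta$ is then a word of bounded length in the $\zeta_l$ and in powers $g^t$ with $|t|\le Cjm^s$. For small $c$, each letter moves $\tilde f_z$ negligibly, as required.

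Now put $U_j(q)=\psi_1(q)^{-1}\tilde f_y(g)^{-j}\psi_{g^j}(q)$. It lies in $E(r)$ by Lemma 4.3. Up to negligible errors,
$$U_j(q)=U_1(q_0)\cdots U_1(q_{j-1})=U_1(q)^j.$$
Hence $U_1(q)$ is negligible after rescaling, which proves the first statement. The second follows by taking $g=y^{-1}z$ in (4.1). ∎

Let $a$ be a seed or a homogeneous element of $\mathfrak e$, of weight $\alpha$. We say that $a$ *forces* the vectors in the image of $D_a^\rho$ in $\mathfrak e^{\rho\alpha}$. These span the directions, of weight at most $\alpha$, in which the increments of the maps $\phi$ along $a$ differ non-negligibly.

If $a\in\mathfrak e$ forces only vectors of an ideal $I$, then those increments are nearly $e^{ta}$ modulo $I$. Indeed, the slopes converge at a polynomial rate as in Lemma 4.3, Lemma 4.4 identifies the limit, and (S) handles the higher weights.

A graded ideal $I$ of $\mathfrak f$ contained in $\mathfrak e$ is *stable* if it contains all vectors forced by its elements. Equivalently, the maps $\phi$ nearly permute its cosets. By (M), it suffices to check this on generators.

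**Lemma 4.5.** *Let $a$ lie in $I$, where $I$ is stable or $I=\mathfrak f$. Let $\xi\in\mathfrak e^*$ be homogeneous and vanish on $[I,\mathfrak e]$. If $\xi(u)$ is nearly polynomial on $a$-lines for all rescaled maps, then $\xi$ kills every vector forced by $a$.*

*Proof.* Let $\rho\le1$ be the weight of $\xi$ divided by that of $a$. Before rescaling, the increments of $\xi(u)$ on a segment of length $T$ agree, up to $T^{\rho-c}$, with those of a polynomial of size $T^\rho$. Restrict to a segment of length $t=T^{1-c'}$.

If $\rho<1$, the increments there are $\lesssim t^{\rho-c}$. If $\rho=1$, the slopes at lengths $t$ and $2t$ differ by $\lesssim t^{-c}$. They therefore converge at that rate, to a limit independent of $g$ and $p$ by Lemma 4.4. In both cases $\nu_a(\xi)<\rho$. ∎

### 4.4 Consequences of minimality.

**Lemma 4.6.** *Let $J$ be a graded ideal of $\mathfrak f$ containing the seeds. If $J$ contains every vector forced by a seed or by an element of $J\cap\mathfrak e$, then $J=\mathfrak f$. This applies in particular if the maps $\phi$ are nearly constant modulo $J$ along a set of generators of $J$.*

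*Proof.* Otherwise, multiply the weights on $\mathfrak e/(J\cap\mathfrak e)$ by $1-\epsilon$ and keep the other weights. The bracket conditions persist because $J$ is an ideal containing the seeds. For small $\epsilon$ the inclusions $D_a^\rho\subset E^{\rho\alpha}$ persist too, by hypothesis. This gives a smaller admissible filtration. The last sentence follows from (M). ∎

The *level* $V^\lambda$ is the part of $\mathfrak e/[\mathfrak f,\mathfrak e]$ of weight $\lambda$. A *generator coordinate* is a nonzero functional on a level.

**Corollary 4.7.**

*(a) $V^\lambda=0$ for $\lambda>2$.*

*(b) There is no generator coordinate $\xi$ such that $\xi(u)$ is nearly polynomial for all rescaled maps.*

*(c) Every stable ideal satisfies $[\mathfrak e,I]=[I,I]$.*

*Proof.* For (a), let $\lambda>2$ be the top level. Apply (S) and Lemma 4.6 to the ideal generated by the seeds and all elements of weight less than $\lambda$. For (b), apply Lemmas 4.5 and 4.6 to the kernel of $\xi$.

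For (c), apply Lemma 3.1 to $\phi L_p\phi^{-1}$. It shows that $\phi(q)^{-1}\phi(p)^{-1}\phi(pq)$ nearly lies in the kernel of the action on $I/[I,I]$. If this kernel did not contain $\mathfrak e$, some generator coordinate $\xi$ would vanish on its intersection with $\mathfrak e$. Then $\xi(u)$ would be nearly additive, contrary to (b). ∎

**Lemma 4.8.** *Let $I$ be stable, and let $b\in I$ force a vector $b'$ of the same weight. Then $[a,b']\in[\mathfrak e,I]$ for every seed $a$.*

*Proof.* Let $\xi$ vanish on $[\mathfrak e,I]$ and have the weight of $[a,b]$. Apply $\phi$ to the closed loop
$$[e^{tb},[e^{tb},\dots,[e^{tb},e^{\epsilon a}]\dots]]$$
with $s$ commutators. Modulo $[\mathfrak e,I]$, the increments along $b$ are central in $\mathfrak e$ and have weight at most that of $b$. The increments along $e^{\epsilon a}$ contribute $O(\epsilon^{1+c})$ to $\xi$ by themselves.

So $\xi$ of the image loop equals $\pm\epsilon$ times the $s$th difference of $(a\xi)(u)$ along the $b$-line, up to $O(\epsilon^{1+c})$. Take $\epsilon$ to be a small negative power of $r$. Then $(a\xi)(u)$ is nearly polynomial on $b$-lines, and Lemma 4.5 gives $\xi[a,b']=0$. ∎

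**An idempotent.** The following construction does not depend on the seeds. Use bars for images in $\bar{\mathfrak b}=\mathfrak b/\mathfrak b_2$, and let
$$\mathcal A=\{\theta\in\operatorname{End}\bar{\mathfrak b}:\theta\bar a\in\bar D_a^1\text{ for all }a\in\mathfrak b\}.$$
Then $\mathcal A\bar a=\bar D_a^1$. Indeed, consider the mean slopes of the maps $\psi_g$ on $r$-balls in cosets of $B$. Their differences lie within $\lesssim r^{-c}$ of $\mathcal A$. An increment along $e^{r^2a}$ is, up to a relative error $r^{-c}$, a sum of such slopes applied to $\bar a$. So $\xi(\mathcal A\bar a)=0$ implies $\nu_a(\xi)<1$.

Let $\mathcal B$ be the possibly non-unital algebra generated by $\mathcal A$. Choose an idempotent $\varepsilon\in\mathcal B$ lifting the identity of $\mathcal B/\operatorname{rad}\mathcal B$. Let $\mathfrak b^0\subset\mathfrak b$ be the preimage of $\ker\varepsilon$.

## 5 Blocks.

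### 5.1 Block maps.

For $M\subset V^\lambda$, let $I(M)$ be the ideal of $\mathfrak f$ generated by the preimage of $M$ and by all elements of $\mathfrak e$ of weight less than $\lambda$. Call $M$ *stable* if $I(M)$ is. The subspaces $0$ and $V^\lambda$ are stable, as are sums and intersections of stable subspaces.

A *class* is a quotient $M/M'$ of consecutive terms in a maximal stable chain. It is *trivial* if the preimage of $M$ forces only vectors of $I(M')$. A trivial class is one dimensional, and any other class is spanned by forced vectors.

Let $M'\subset M$ be stable and $W=M/M'$. Divide $\mathfrak e$ either by $I(M')$ or by the ideal of $\mathfrak e$ with the same generators. The Carnot group $N$ generated by $W$ in the quotient is a *block*. By (M) and (S), the rescaled maps nearly induce maps of $N$. Those with $g=p=1$ are the *block maps*, and their limits as $r\to\infty$ are the *limit maps*. They have three properties.

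- Translating or dilating a block map by at most $r^c$ nearly gives a block map. This follows from (4.1), because $\operatorname{ad}\Delta$ raises weights.
- For fixed $y,z$, the block maps tend to the identity, by Lemma 4.4.
- Block maps are bilipschitz with a uniform constant, up to negligible additive errors. Indeed, let $m(t)$ be the largest $W$-coordinate of an increment along $e^{ta}$ before rescaling, where $a$ lifts a unit vector of $W$. Generator coordinates kill brackets of full weight, so the first property gives $m(2t)\le2m(t)+Ct^{1-c}$. Thus $m(t)\le Ct$, and (S) controls the other layers.

Suppose that $M=V^2$, that $[n,W]\subset[W,W]$ modulo $I(M')$, and that $W$ has no stable line. Then we may adjoin $n$ to the first layer, and we call the result a block too. Elements of $\mathfrak l_n\cap E^2$ have speed $2+\sigma$, so they force nothing as vectors of weight 2, and their images in $W$ vanish. We can therefore choose the $W$-coordinates to vanish on $\mathfrak l_n$, and the three properties follow as before.

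In every block, a subspace of the first layer is *stable* if the first layer increments along it nearly lie in it.

### 5.2 Blocks of step at least three.

Give a basis $e_i$ of $W$ real weights $\beta_i$. This filters $\mathfrak n$. Let $N_\beta$ be the associated graded Carnot group. It is the limit, as $\Lambda\to\infty$, of $N$ with the metric making the vectors $\Lambda^{\beta_i}e_i$ orthonormal.

**Lemma 5.1.** *If the subspaces $\operatorname{span}\{e_i:\beta_i\ge t\}$ are preserved by all graded automorphisms of $N$ and of $N_\beta$, then they are stable.*

*Proof.* Shift the weights so that $\beta_i\le0$. Let $\Lambda(r)$ be the first power of 2 such that, for some block map of scale $r$ and some $\beta_j<\beta_i$, the $j$th coordinate moves by more than $\Lambda^{\beta_j}$ on an $e_i$-segment of length $\Lambda^{\beta_i}$. Pansu's theorem on $N$ gives $\Lambda(r)\to\infty$. We are done if $\Lambda(r)\ge r^c$ for large $r$.

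Otherwise, choose scales by Lemma 2.2 with $\eta\to0$. In the metrics above, the offending block maps converge to a bilipschitz map of $N_\beta$ whose $j$th coordinate varies along an $e_i$-line. Some Pansu differential of this map fails to preserve the flag, a contradiction. ∎

**Proposition 5.2.** *The block of a class has step at most two.*

*Proof.* Suppose not. We show first that the linearized contact equation has finite type, and then that the block maps are nearly affine.

**Optimal weights.** This step follows Kempf [Ke]. The subspace of $W$ which kills all triple brackets is stable by Lemma 5.1, so it is zero.

Call a weighted basis *feasible* if $[e_i,[e_j,e_k]]=0$ whenever $\beta_i+\beta_j+\beta_k>0$. This depends only on the filtration. The function $\sum e^{-\beta_i}$ has a minimum on feasible filtrations, since a weight tending to $+\infty$ would produce a vector killing all triple brackets. Any two filtrations have a common adapted basis, so strict convexity makes the minimizer $\beta$ unique. It is therefore invariant under the automorphisms of $N$.

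If an automorphism of $N_\beta$ moved $\beta$, convexity would give a better filtration $\beta'$ feasible for $N_\beta$. Passing to a limit under the grading, we may take $\beta'$ to have a $\beta$-homogeneous adapted basis. Then $\beta+t(\beta'-\beta)$ is feasible for $N$ when $t$ is small, which is impossible. So Lemma 5.1 applies. As $W$ is a class, all $\beta_i$ are equal, and hence zero.

**Finite type.** On the free nilpotent group $\Phi$ over $W$, consider the system
$$D_au^{k+1}=[u^k,a]\qquad(a\in W),\tag{5.1}$$
where $u^k$ takes values in the $k$th layer of $\mathfrak n$. Suppose it has a solution $e^\zeta\hat u$ as in Lemma 2.1(a). Then $b=\hat u^1\ne0$ and $[[b,a],a']=\zeta(a)\zeta(a')\hat u^3$. This is symmetric in $a,a'$, so $b$ commutes with $[W,W]$. It follows that $\hat u^3\ne0$ and $\zeta(b)=\zeta(\bar b)=0$.

Let $Y$ be spanned by the real and imaginary parts of $b$. Let $Y'$ be a complement to the real kernel of $\zeta$. Then $\dim Y'\le\dim Y$. Put weight $2t$ on $Y$, weight $-t$ on $Y'$, and weight $0$ on a complement of $Y$ in that kernel. This is feasible, and it improves on $\beta=0$ for small $t>0$. So there is no such solution, and Lemma 2.1(a) applies to (5.1).

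**An extremal slope.** Extreme slopes are also used in [AY, MST]. Let $\mu$ be the supremum of the squared Hilbert–Schmidt norms on $W$ of the differentials of limit maps. Fix a small $\delta$ and a differential $A_0$ with $|A_0|^2>\mu-\delta$. For arbitrarily large $R$, some block map of scale $R$ is $\delta^2$-close to $A_0$ on $B(1/\delta)$. In this proof we measure scales by lengths in the first layer.

Starting from this map, each $p\in\Phi$ and each $r$ give a block map of scale $r$ based at $p$. Regard its first layer $v$ as a function on $\Phi$. On a ball of fixed radius, define:

- $A(p,r)$, the mean slope of $v$;
- $\beta(p,r)$, the distance from $v$ to the affine maps in $L^2$;
- $\gamma(p,r)$, the same distance in the dual of $C_0^m$, for a large fixed $m$.

Take $r_0$ so large that $r_0^{-c}\le\delta^2$ and that, for $r\ge r_0$, a negligible mollification makes $|Dv|^2\le\mu+\delta$. Call $(p,r)$ *good* if $|A(p,r)-A_0|\le\delta$. For a good pair, expanding the square gives $\|Dv-A\|_2\le C\sqrt\delta$.

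Compare the map with the homomorphism $\Phi\to N$ of slope $A$, and let $u$ be the logarithm of their ratio. Horizontality gives
$$D_au^{k+1}=[u^k,Aa]+O(|u^{\le k}|\,|Dv-A|+r^{-c}).$$
After a left translation, the Poincaré inequality gives $\|u\|_2\le C(\beta+r^{-c})$. So the error term is $O(\sqrt\delta\,\beta+r^{-c})$ in $L^1$. By Lemma 2.1(a), $v$ is weakly that close to a polynomial of bounded degree. For any small $\theta$ we conclude that
$$\gamma(p,\theta r)\le C\theta\,\gamma(p,r)+C_\theta\big(\sqrt\delta\,\beta(p,r)+r^{-c}\big).\tag{5.2}$$
Fix $\theta$ so that the first term is a strong contraction. Telescoping mollifications of $v$ also gives
$$\beta(p,r)\le C\sum_{-C\le i\le j}2^{-i}\sup_{d(p,p')\le Cr}\gamma(p',2^{-i}r)+C2^{-j}\sqrt\delta+Cr^{-c}.\tag{5.3}$$

**The slope does not drift.** Put $\rho(p)=r_*+(|p|-R)_+^2/R$. Let $r_*\ge r_0$ be least such that $(p,r)$ is good whenever $\rho(p)\le r\le R$.

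Fix $k$. At scales $r\ge2^{-k}\rho(p)$ we still have $\|Dv-A\|_2\le C_k\sqrt\delta$. Iterating (5.2) gives $\gamma\le C_k\delta$ there.

Let $\Theta$ be the least constant such that $\gamma\le\Theta h$ for $\rho(p)\le r\le R$, where
$$h=(\rho(p)/r)^c+(r/R)^c.$$
Within distance $Cr$ of $p$ we have $\rho\le C(\rho(p)+r^2/R)$. Stop the sum (5.3) at $2^{-k}$ times this bound. We get
$$\beta\le Ch\,(\Theta+C_k\delta+2^{-k}\sqrt\delta).$$
Substituting in (5.2) yields
$$\Theta\le\tfrac12\Theta+C\sqrt\delta\,(\Theta+C_k\delta+2^{-k}\sqrt\delta)+C\delta^2.$$
Choose $k$ large and then $\delta$ small, so that $\Theta$ is a small fraction of $\delta$. Summing over scales gives $|A-A_0|\le C\Theta+C\delta^2\le\delta/2$. Hence $r_*=r_0$, and
$$\gamma(1,r)\le(r_0/r)^c+(r/R)^c.\tag{5.4}$$

**Conclusion.** Since $X$ is minimal, any given block map of scale $r$ is nearly reproduced by moving our $y$ and $z$ a distance independent of $R$. By Lemma 4.4, this changes the map at scale $R$ negligibly. Letting $R\to\infty$ in (5.4), we find that every block map is nearly affine in the first layer. By Lemma 4.5 the class is trivial, hence one dimensional. This is a contradiction. ∎

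### 5.3 Blocks of step two.

Let $N$ be a two-step block with first layer $V$. A *conjugated translation* is a map $\Psi L_q\Psi^{-1}$, where $\Psi$ is a limit map.

**Lemma 5.3.** *Suppose $A=\{a\in V:[a,V]\subset[A,V]\}$ and the conjugated translations permute the cosets of $\langle A\rangle$. Then $A$ is stable.*

*Proof.* For a subspace $A'$ of the same dimension as $A$, let $d_{A',\Lambda}$ be the Carnot metric in which $A'^\perp$ is stretched by $\Lambda$. Each limit map $\Psi$ has $D\Psi^{-1}A$ equal to a constant subspace $A'$. So it is uniformly bilipschitz from $d_{A',\Lambda}$ to $d_{A,\Lambda}$.

Fix $C_0$ much larger than that bilipschitz constant. Say that a block map *fits* $\Lambda$ if, for some $A'$, it and its inverse take the unit balls of these two metrics into the $C_0$-balls. Let $\Lambda(r)$ be the first power of 2 which some block map of scale $r$ does not fit. Then $\Lambda(r)\to\infty$.

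Comparing nested balls shows that the subspaces $A'$ at adjacent points and scales make an angle $O(1/\Lambda)$. If $\Lambda(r)\ge r^c$ for large $r$, these subspaces converge at a polynomial rate as $r\to\infty$. The limit is $A$, since the block maps tend to the identity. So $A$ is stable in this case.

Otherwise, choose scales by Lemma 2.2 with $\eta$ small, and take maps which do not fit $\Lambda(r)$. Use the subspaces $A'$ supplied at $\Lambda(r)/2$. Summing the angles, we see that the maps and their inverses are almost Lipschitz. They converge to a homeomorphism $F:N_1\to N_0$ of two-step groups. Here $N_0$ is as in Lemma 3.3, with $S=A^\perp$. The first layer of $N_1$ is $S'\oplus A'$, and $F$ takes cosets of $\langle S'\rangle$ onto cosets of $\langle S\rangle$ by uniformly bilipschitz maps. These maps of cosets are induced by limit maps.

By Lemma 3.1, the brackets of the first layer of a limit map with $A$ are additive modulo $[A,A]$. So the brackets of the $S$-coordinate of $F$ with $A$ are affine on each coset of $\langle S'\rangle$. Different cosets diverge sublinearly, so the linear part is the same for all of them.

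Thus every map $FL_qF^{-1}$ satisfies the hypotheses of Lemma 3.3, and so permutes the cosets of $\langle A\rangle$. The preimages of these cosets under $F$ are then the cosets of a closed connected subgroup. By (S), this subgroup is generated by a complement $A''$ of $S'$. So $F$ respects the two splittings, and it is bilipschitz with constant less than $C_0$ once $A'$ is replaced by $A''$. Our maps therefore did fit $\Lambda(r)$, a contradiction. ∎

**Proposition 5.4.** *Let $W\subset V$ be a stable hyperplane. Suppose that $[P,V]=[P,P]\ne0$ for every nonzero stable $P\subset W$. Then there is a stable line not contained in $W$.*

*Proof.* Replace $V$ by a minimal stable subspace not contained in $W$, and $W$ by its intersection with this subspace. Suppose $W\ne0$.

Let $K$ be generated by the differentials of the conjugated translations. Let $Z_0$ be a maximal proper $K$-invariant subspace of $Z=[V,V]=[W,W]$. By Lemma 5.3, the radicals of the $Z/Z_0$-valued bracket on $V$ and on $W$ are stable. The first lies in $W$, by the minimality of $V$. The hypothesis then shows that they are equal. Divide by the ideal they generate.

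The $Z/Z_0$-valued bracket is now nondegenerate on both $V$ and $W$. By parity, $\dim Z/Z_0>1$, so $K$ acts nontrivially on $Z/Z_0$. We will show that $V$ is irreducible, which contradicts the invariance of $W$.

Let $L\ne0$ be invariant, and let $T$ be a differential of a conjugated translation. Lemma 3.1 gives $[(T-1)V,L]\subset[L,L]$. Apply the map to the loop $[e^b,[e^b,e^{\epsilon a}]]$ with $b\in L$, as in Lemma 4.8. This shows that the bracket of its first layer with $a$ is affine on $b$-lines modulo $[L,L]$. By small displacement, $[(T-1)L,V]\subset[L,L]$. So $K$ acts trivially on $[L,V]/[L,L]$, and $[L,L]$ must map onto $Z/Z_0$.

Take $L$ irreducible. As in Lemma 3.3, the unipotent radical moves $V$ only by vectors orthogonal to $L$, so $L$ has an invariant complement $L'$. Suppose $L'\ne0$. The $L$-coordinate of a limit map $\Psi$ is constant along the ideal generated by $D\Psi^{-1}L'$, and vice versa. The $Z/Z_0$-component of $D\Psi$ is determined by the derivative of either coordinate, so it is constant. Then $K$ acts trivially on $Z/Z_0$, a contradiction. ∎

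## 6 Quasi-isometries of nilpotent groups.

We now prove the main theorem, in three steps.

- First, we determine the brackets of $\mathfrak e$.
- Second, we bound the weight of a functional which satisfies a linear relation involving the seeds.
- Finally, we deduce that $\mathfrak b$ has step at most two, and we average the derivative of $f$.

### 6.1 The brackets of $\mathfrak e$.

**Proposition 6.1.** *The ideal $[\mathfrak e,I(V^\lambda)]$ has all its weights at most $2\lambda$. Consequently the bracket of $\mathfrak e$ factors through $\bigoplus\Lambda^2V^\lambda$, and the seeds kill $[\mathfrak e,\mathfrak e]$.*

*Proof.* Let $W=M/M'$ be a class, and put $I=I(M)$ and $I'=I(M')$. By induction it suffices to show that $Q=[\mathfrak e,I]/[\mathfrak e,I']$ is spanned by $[W,W]$.

Suppose the class is trivial, and put $J_0=I'+[\mathfrak e,I]$. Modulo $J_0$, the function $u$ is nearly constant along the generators of $I$, and hence on the cosets of $I$ by (M). So every graded ideal between $J_0$ and $I$ is stable. Choose a chain of them with one dimensional quotients. Corollary 4.7(c) gives
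$$[\mathfrak e,J_i]=[J_i,J_i]\subset[\mathfrak e,J_{i-1}].$$
Hence $Q=[\mathfrak e,Q]$, and $Q=0$.

Otherwise $W$ is spanned by forced vectors, so Lemma 4.8 gives $I=W+[\mathfrak e,I]+I'$. By Corollary 4.7(c), $Q=[W,W]+[\mathfrak e,Q]$. By Proposition 5.2, $[W,[W,W]]$ vanishes in $Q$. The Jacobi identity gives $[\mathfrak e,[W,W]]\subset[W,Q]\subset[\mathfrak e,[\mathfrak e,Q]]$. So $[\mathfrak e,Q]=0$.

For the last sentence, consider a nonzero bracket of monomials, and let $\lambda$ be the lowest level occurring in it. Its weight is at most $2\lambda$, so it is a bracket of two generators of level $\lambda$. ∎

### 6.2 The weight of a functional.

**Proposition 6.2.** *Suppose $n\in\mathfrak b^0$. Let $\ell\in\mathfrak b^*$ vanish on $\mathfrak b_4$, and suppose that $\kappa=n\ell-x^2\ell$ vanishes on $\mathfrak b^0$. Then $\ell$ has weight at most $2$.*

*Proof.* Suppose its weight is $\tau=2\lambda>2$. Let $\ell_0\in\mathfrak e^*$ be its leading part, and put $\kappa_0=n\ell_0-x^2\ell_0$. By Proposition 6.1, $\Omega=\ell_0[\cdot,\cdot]$ is a form on $V^\lambda$. Let $M$ be the largest stable subspace of its kernel, and put $W=V^\lambda/M$.

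**The functional $\kappa_0$ factors through $W$.** Both $\ell_0$ and $x\ell_0$ vanish on $[\mathfrak e,I(M)]$. Let $P\subset E^{\tau-2}$ be the preimage of the part of $I(M)$ of weight $\tau-2$. By Lemma 4.8, $\kappa$ kills $D_b^1$ for all $b\in P$. So it kills $\varepsilon\bar P$. Since $\kappa=\kappa\circ\varepsilon$, it kills $P$.

Thus $\kappa_0$ vanishes on $I(M)$. If $\lambda\ne2$, this ideal contains everything of weight $\tau-2$, and $\kappa_0=0$. If $\lambda=2$, then $\kappa_0$ is a functional on $W$.

**The seeds other than $n$ kill $\ell_0$.** Pull $h=\ell_0(u)$ back to the free nilpotent group on the seeds and a basis of the levels. All these directions have weight less than $\tau$. Subdivision shows that, up to negligible distributions:

- $D_ah=(a\ell_0)(u)$ for each seed $a\ne n$;
- $D_nh=(n\ell_0)(u)$, plus terms built from the $W$-coordinates;
- $D_bh$ is built from the $W$-coordinates, for each generator $b$ of a level.

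Likewise $D_a\xi(u)=(a\xi)(u)$ for a seed $a$ whenever $\xi$ kills $[\mathfrak e,\mathfrak e]$ and is heavier than $a$.

Let $\mathfrak i$ be the ideal generated by the seeds other than $n$. These seeds have weight less than $\lambda$, so the $W$-coordinates are nearly invariant under $\exp\mathfrak i$, by (S) and (M). Hence the derivative of $h$ along any right-invariant field from $\mathfrak i$ nearly solves the system of Lemma 2.1(b), and is nearly polynomial as a distribution.

For a seed $a\ne n$, the field $D_a$ is a polynomial combination of those right-invariant fields. So $(a\ell_0)(u)$ is nearly polynomial. If $a\ell_0\ne0$, apply further seeds until the next step would always give zero. The result is a generator coordinate which is nearly polynomial, contrary to Corollary 4.7(b).

Thus $a\ell_0=0$ for $a\ne n$, and $n\ell_0=\kappa_0$. It follows that $\ell_0$ vanishes on $I(M)$. It also follows that $W\ne0$, since otherwise $\ell_0$ would be a generator coordinate of weight greater than 2. In particular $1<\lambda\le2$.

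**The block $W$.** Let $N$ be the block of $W$ modulo $I(M)$. By Corollary 4.7(c) and the choice of $M$, every nonzero stable $P\subset W$ has $[P,W]=[P,P]\ne0$. So $W$ has no stable line. By Proposition 5.4 it has no one dimensional class. Every stable $P$ is therefore spanned by forced vectors, and Lemma 4.8 gives $[n,P]\subset[P,P]$.

**Heavier directions do not move $W$.** Let $a$ be a generator or the seed $n$, of weight $\alpha$ with $\lambda<\alpha\le2$. By comparing weights, $a$ commutes with $W$, and the algebra spanned by $a$ and $\mathfrak e/I(M)$ retracts onto $\mathfrak n$. Suppose $a$ forces a nonzero vector of $W$.

Let $m(t)$ be the largest $W$-coordinate of the deviation along $a$-segments of length at most $t$, before rescaling and with $g=p=1$. Take $\rho>1/2$ slightly less than $\lambda/\alpha$. Then $m(t)/t^\rho$ is unbounded. Choose values of $t$ at which it is at least half its previous supremum, and rescale $N$ so that $m(t)$ becomes 1.

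By (S), the limit is a $\rho$-Hölder path $\phi_t$ of uniformly bilipschitz maps of $N$, whose first layer depends on $t$. Extend the path periodically by reflection. Then $(q,t)\mapsto(\phi_t\phi_0^{-1}q,t)$ contradicts Lemma 3.3.

**The seed $n$ does not move $W$.** Only the case $\lambda=2$ remains. Coordinates on $\bar{\mathfrak b}$ have exponent at most $1/2$ along $\mathfrak b_2$, so the image $P$ of $\mathfrak b_2\cap E^2$ in $W$ is stable. Since $\ell(\mathfrak b_4)=0$, we have $\Omega(P,W)=\Omega(P,P)=0$, and so $P=0$.

Thus $W$ is a subquotient of the $\mathcal B$-module $\bar{\mathfrak b}$. It has no trivial class, so $\varepsilon$ acts on it as the identity. Adjoin $n$ to the block. Proposition 5.4 gives a stable line spanned by $n+b$ with $b\in W$. The vector $n+b$ forces nothing in $W$, so $\varepsilon(n+b)$ vanishes in $W$. Since $\varepsilon n=0$, we get $b=0$.

**Conclusion.** Let $J$ be generated by the seeds, $I(M)$, and the generators of the levels above $\lambda$. The quotient $\mathfrak f/J$ is generated by $W$. We have shown that the $W$-coordinates of $\phi$ are nearly constant along every generator of $J$. By (S), so are the remaining coordinates of $\mathfrak f/J$. This contradicts Lemma 4.6. ∎

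### 6.3 Averaging the derivative.

We now prove Theorem 1.2.

**Theorem 6.3.** *If $G$ and $H$ are quasi-isometric simply connected nilpotent Lie groups, then $G\cong H$.*

*Proof.* By symmetry it suffices to find a surjective homomorphism $\mathfrak g\to\mathfrak h$. The plan is as follows.

- Proposition 6.2 shows that $\mathfrak b$ has step at most two and that $\mathfrak w$ acts almost trivially on it.
- The obstruction to lifting $\pi$ is then a quadratic polynomial.
- This polynomial vanishes at the ergodic mean of the derivative of $f$.

**The ideal $\mathfrak b$ has step at most two.** Put $\mathfrak c=\mathfrak b+\mathfrak w$. Let $\ell\in\mathfrak b^*$ vanish on $\mathfrak b_4$, and let $\mathfrak k$ be the kernel of the form $\ell[\cdot,\cdot]$ on $\mathfrak b^0$.

For $b\in\mathfrak k$, apply Proposition 6.2 with $x=0$ and $n=b$. Each $a\in\mathfrak l_b$ has speed $2+\sigma$, so $\ell[a,\mathfrak b]=0$. By Lemma 4.3, $\ell(\operatorname{Ad}(e^{w(z)})a)$ is bounded in $z$. Descending induction along the lower central series shows that $\ell[w(z),a]$ is bounded, and hence that $\ell[\mathfrak w,a]=0$. Thus $\ell[\mathfrak c,[\mathfrak h,\mathfrak k]]=0$.

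For $x\in\mathfrak c$, the functional $x^2\ell$ therefore vanishes on $\mathfrak k$. So it agrees on $\mathfrak b^0$ with $n\ell$ for some $n\in\mathfrak b^0$. Apply Proposition 6.2 with these seeds. Since $[x,[x,\mathfrak b]]\subset E^{>2}$, we get $\ell[x,[x,\mathfrak b]]=0$.

As $\ell$ was arbitrary, $[x,[x,\mathfrak b]]\subset\mathfrak b_4$ for all $x\in\mathfrak c$. Polarizing gives $[x,[b,b']]\equiv-[b,[x,b']]$ modulo $\mathfrak b_4$, for $b,b'\in\mathfrak b$. The Jacobi identity then gives $3[x,[b,b']]\equiv0$. Hence $\mathfrak b_3=0$. Writing $\mathfrak m=\mathfrak b_2$ and $\mathfrak z=[\mathfrak c,\mathfrak b]$, we obtain
$$[\mathfrak c,\mathfrak m]=0,\qquad[\mathfrak b,\mathfrak z]=0.\tag{6.1}$$

**The obstruction.** Let $\mathcal S$ be the set of homomorphisms $\mathfrak g\to\mathfrak h/\mathfrak m$ lifting $\pi$. It is defined by affine equations. The mean of $\tilde\omega=\tilde f^{-1}d\tilde f$ over an $R$-ball solves them up to $\lesssim R^{-1}$, so $\mathcal S$ contains an element $\varphi_0$.

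Let $\mathsf c$ be a cocycle defining the extension $\mathfrak h\to\mathfrak h/\mathfrak m$. For $\varphi\in\mathcal S$, let $o(\varphi)$ be the class of $\varphi^*\mathsf c$ in $H^2(\mathfrak g,\mathfrak z)$. This is a quadratic polynomial in $\varphi$. It is the obstruction to lifting $\varphi$ modulo $\mathfrak z$ to a homomorphism $\mathfrak g\to\mathfrak h$.

By (6.1), $o$ is unchanged when $\varphi$ is conjugated by $e^w$ with $w\in\mathfrak w$. Modulo $\mathfrak z$, this conjugation adds $[w,\varphi_0]$ to $\varphi$. So $o$ descends to the image of $\mathcal S$ in
$$\mathcal Q=\operatorname{Hom}(\mathfrak g,\mathfrak h/\mathfrak z)/[\mathfrak w,\varphi_0].$$

**Smoothing.** The $\bar{\mathfrak b}$-valued form $\theta_0=\tilde\omega-\varphi_0$ is closed for the differential $d$ twisted by $\pi$. It is $\lesssim1$ on the $R$-ball. Choose a basis $X_1,\dots,X_m$ of $\mathfrak g$ with $[\mathfrak g,X_k]\subset\operatorname{span}(X_1,\dots,X_{k-1})$. Put $\rho_0=R$ and $\rho_k=\rho_{k-1}^c$ for a sufficiently small $c$.

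Let $S_k$ average the coefficients of a form along $X_k$-lines, using a smooth kernel of width $\rho_k$ with many vanishing moments. Put $\theta_k=S_k\theta_{k-1}$. Commutators with $X_k$ involve only earlier directions. So by induction, $d\theta_k$ and the derivatives of $\theta_k$ along $X_1,\dots,X_k$ are $\lesssim1/\rho_k$.

Cartan's formula reads $d\iota_{X_k}+\iota_{X_k}d=D_{X_k}+N$, where $N$ is a constant operator with $N^j=0$ for some $j$. Thus $D_{X_k}^j$ is a multiple of $D_{X_k}+N$. By the vanishing moments, $1-S_k$ is $D_{X_k}^j$ composed with a convolution of norm $O(\rho_k^j)$. It follows that
$$|\theta_{k-1}-\theta_k-dV_k|\lesssim\rho_k^C/\rho_{k-1}$$
for a function $V_k$ with $|V_k|\lesssim\rho_k^C$.

Since $\mathsf c$ is a cocycle, replacing $\theta_{k-1}$ by $\theta_k$ changes $(\varphi_0+\theta)^*\mathsf c$ by the differential of a form of size $\lesssim\rho_k^C$, up to $O(R^{-c})$. By the Maurer–Cartan equation, $(\varphi_0+\theta_0)^*\mathsf c$ is the differential of a form of size $\lesssim1$. So the mean of $(\varphi_0+\theta_m)^*\mathsf c$ over the $R$-ball, with a smooth weight, is within $O(R^{-c})$ of a coboundary.

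At each point, $\varphi_0+\theta_m$ is within $O(R^{-c})$ of an element $\varphi_R(p)\in\mathcal S$. We conclude that
$$\text{the mean of }o(\varphi_R(p))\text{ over the }R\text{-ball tends to }0.\tag{6.2}$$
This holds uniformly for all $f\in X$.

**The ergodic mean.** Modulo $\mathfrak z$ we have
$$\tilde\omega=\omega-dw+[w,\varphi_0]+\tfrac12[w,dw].$$
Put $S=S_m\cdots S_1$. In $\mathcal Q$, the element $\varphi_R$ agrees up to $O(R^{-c})$ with $S(\omega-dw+\frac12[w,dw])$. The kernel of $S$ has mass one and bounded total variation, and is asymptotically invariant.

The coefficients of $\omega-dw$ are continuous functions on $X$. To treat the last term, fix $Y\in\mathfrak g$ and put
$$a_T(p)=\frac1T\int_0^T\big[w(pe^{tY})-w(p),\,D_Yw(pe^{tY})\big]\,dt.$$
This is also a continuous function on $X$, and
$$a_{2T}(p)=\tfrac12\big(a_T(p)+a_T(pe^{TY})\big)+O(T^{-1/2}).$$
Doubling $T$ up to a small power of $R$ gives $S[w,D_Yw]=Sa_T+O(T^{-1/2})+o(1)$ for every fixed $T$.

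Fix an ergodic invariant probability measure on $X$. By the mean ergodic theorem, the images of the $\varphi_R(p)$ in $\mathcal Q$ converge in $L^2$ to a constant $\varphi$. They are also uniformly bounded. So (6.2) gives $o(\varphi)=0$.

**Conclusion.** We obtain a homomorphism $\mathfrak g\to\mathfrak h$ which agrees modulo $\mathfrak h_2$ with the mean of $\omega$ over $X$. If it were not surjective, some nonzero homomorphism $\xi:H\to\mathbb R$ would have $\xi\circ\omega$ of mean zero. By the mean ergodic theorem and the Lipschitz bound, the supremum of $|\xi\circ f|$ on the $r$-ball would then be $o(r)$ in probability. This is impossible, because the image of that ball is coarsely dense in a ball of radius $r/C$. So the homomorphism is surjective. ∎
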